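\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ee}{\mathfrak e}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\negl}{O(t^{-\infty})}
\DeclareMathOperator{\im}{Im}
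\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Asymptotic stability of flat-top BGK waves with trapped particles\\ in the Vlasov--Poisson equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We prove nonlinear asymptotic stability for periodic BGK waves of the one-dimensional Vlasov--Poisson system whose distribution is constant inside and near the separatrix. The amplitude is arbitrary, subject to a spectral condition, and the perturbation is Gevrey and supported among the passing particles. The potential converges at a stretched exponential rate to that of a nearby wave, whose shape and speed are selected by the evolution. We verify the spectral condition for Langmuir waves of the kind described by O'Neil, in which the flat region is barely larger than the trapping region. As a result, every sufficiently cold Maxwellian is a limit in $H^s$, $s<3/2$, of asymptotically stable waves with trapped particles.

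\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

We study electrons in a uniform neutralizing background,
\begin{equation}\label{VP}
\p_tf+v\p_xf-\p_x\phi\,\p_vf=0,\qquad -\p_x^2\phi=\rho-\bar\rho,\qquad \rho=\int_\R f\,dv .
\end{equation}
Here $(x,v)\in\T\times\R$, the period is $2\pi$, $\bar\rho$ is the mean of $\rho$, and $\phi$ has mean zero. Since the field is bounded by the mass, smooth nonnegative data with compact support have unique smooth solutions for all $t\in\R$. The system is Galilean invariant. A \emph{BGK wave}, seen in its rest frame, is a steady solution
\begin{equation}\label{wave}
f_0(x,v)=F_0^\pm\big(\tfrac12v^2+\Phi_0(x)\big)\ \text{ for }\pm v\ge0,\qquad \phi=\Phi_0\not\equiv0 .
\end{equation}
Particles with energy below $\max\Phi_0$ are trapped by the wave, and the others are passing. Our question is whether solutions which start near \eqref{wave} settle down to a wave.

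Landau \cite{Lan} predicted that a small disturbance of a Maxwellian loses its electric field without any collisions. Bernstein, Greene and Kruskal \cite{BGK} then found the waves \eqref{wave}, which never decay. O'Neil \cite{ON} explained how such a wave can form: particles moving near the phase velocity become trapped, their distribution is flattened, and the damping stops. Long simulations support this picture \cite{Man}.

The homogeneous side of the story is now well understood. Nonlinear Landau damping for analytic and Gevrey data was proved by Mouhot and Villani \cite{MV}, and simplified and sharpened in \cite{BMM,GNR,IPWW}. Lin and Zeng \cite{LZ} showed that it fails in $H^s$ for $s<3/2$, because BGK waves accumulate at homogeneous states in that topology. Their construction does not say whether any of these waves is stable.

Much less is known near the waves themselves. Large classes are unstable to perturbations of a longer period \cite{GS,Lin}. For perturbations of the same period, Guo and Lin \cite{GL} constructed linearly stable waves. The linearized dynamics has since been studied by Despr\'es \cite{Des}, Had\v zi\'c and Moreno \cite{HM}, Weder \cite{Wed}, and Bian, Grenier, Huang and Pausader \cite{BGHP1,BGHP2}. The closest nonlinear results concern related models and hold up to times of order roughly $\epsilon^{-1}$, for data of size $\epsilon$. Chaturvedi and Luk \cite{CL} treat a gas in a Kepler potential, and Faou, Rousset and Seetohul \cite{FRS} treat inhomogeneous states of the HMF model. We know of no result in the literature which proves nonlinear asymptotic stability of a wave with trapped particles.

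The difficulty resembles the one met by Bedrossian and Masmoudi \cite{BM} near the Couette flow. The flow that does the mixing is not known in advance, because it depends on the final state, and echoes cause a loss of regularity. Their solution has two parts: coordinates determined by the solution, and a time-dependent norm that gives up regularity at the rate dictated by the echoes. We adopt both. Their Fourier multiplier is not available here, since a BGK wave is not translation invariant, and we build the norm from vector fields in space-time instead.

\subsection{Statement and discussion}

Let $p=10/9$ and
\[
\norm{g}_{\mathcal G^B}=\sup_\beta B^{-|\beta|}|\beta|!^{-p}\norm{\p^\beta g}_{L^\infty}.
\]
We call \eqref{wave} a \emph{flat-top wave} if $F_0^\pm\ge0$ belong to some $\mathcal G^B$, vanish for large $h$, and are equal to a common constant for $h\le h_-$, where $h_->\max\Phi_0$. The density is then an analytic function of $\Phi_0$, so $\Phi_0$ is analytic.

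For such a pair $(F,\Phi)$, whether or not it solves the Poisson equation, put $V=\pm\sqrt{2(h-\Phi(x))}$ and $\cA=V\p_x$. For $\im\omega>0$ define
\begin{equation}\label{K}
\cK(\omega)w=\sum_\pm\int (F^\pm)'(h)\,|V|^{-1}(\cA-i\omega)^{-1}\cA w\,dh,\qquad L(\omega)=-\p_x^2-\cK(\omega).
\end{equation}
Thus $\cK(\omega)w$ is the linear density response to the potential $e^{-i\omega t}w(x)$. We show in \S\ref{sec:lin} that $\cK$ extends continuously to the real axis and holomorphically to a disc around $0$. In that disc the Fredholm determinant
\[
D(\omega)=\det\big(1-(-\p_x^2)^{-1}\cK(\omega)\big)
\]
on mean-zero functions is well defined and even. For a wave, translation invariance forces $D(0)=0$. The spectral condition says that there are no other obstructions.
\begin{itemize}
\item[(S)] $L(\omega):H^2_0\to L^2_0$ is invertible for $\im\omega\ge0$, $\omega\neq0$, and the zero of $D$ at the origin has order exactly two.
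\end{itemize}

\begin{theorem}\label{thm1}
Let $f_0$ be a flat-top wave satisfying (S). Fix $B>0$ and an interval $[h_-,h_+]\subset(\max\Phi_0,\infty)$ containing the supports of $(F_0^\pm)'$. For each $\eta>0$ there is $\epsilon>0$ with the following property. Suppose $f_{in}\ge0$,
\[
\norm{f_{in}-f_0}_{\mathcal G^B}\le\epsilon,\qquad \operatorname{supp}(f_{in}-f_0)\subset\{h_-\le \tfrac12v^2+\Phi_0\le h_+\}.
\]
Then there are a speed $c_\infty$, a smooth BGK wave $(F_\infty,\Phi_\infty)$ and a continuous function $f_\infty$ such that $\tilde f(t,x,v)=f(t,x+c_\infty t,v+c_\infty)$ and $\tilde\phi(t,x)=\phi(t,x+c_\infty t)$ satisfy, for all $t\ge0$,
\begin{align}
|c_\infty|+\norm{\tilde f(t)-f_0}_{L^\infty}&\le\eta,\label{main1}\\
\norm{\tilde\phi(t)-\Phi_\infty}_{C^1}+\norm{\tilde f(t)\circ\Psi^t-f_\infty}_{L^\infty}&\le\eta\exp(-\tfrac13t^{1/10}).\label{main2}
\end{align}
Here $\Psi^t$ is the Hamiltonian flow of $\frac12v^2+\Phi_\infty$. Moreover $\tilde f(t)\rightharpoonup F^\pm_\infty(\frac12v^2+\Phi_\infty)$ weakly in $L^2$ as $t\to\infty$.
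\end{theorem}

The next theorem supplies waves to which this applies. Let $M_\theta(v)=(2\pi\theta)^{-1/2}e^{-v^2/2\theta}$. For small $\theta$, let $c_\theta$ be the Langmuir phase velocity, that is, the root near $1$ of $\mathrm{p.v.}\int M_\theta'(v)(v-c)^{-1}dv=1$.

\begin{theorem}\label{thm2}
For every $\Lambda>1$ there is $\theta_0>0$ such that the following holds for all $\theta<\theta_0$, $0\le s<3/2$ and $\eta>0$. There is a flat-top wave satisfying (S), travelling at a speed $c$ with $|c-c_\theta|<\eta$, such that
\[
\norm{f_0(x,v-c)-M_\theta(v)}_{H^s}<\eta,\qquad \norm{\kappa^{-2}\Phi_0+\cos x}_{C^2}<\eta
\]
for some $\kappa>0$. The profiles $F_0^\pm$ equal a positive constant for $h\le\Lambda\kappa^2$, and are strictly monotone immediately above that energy.
\end{theorem}

Together, the theorems show that every $H^s$ neighbourhood of a cold Maxwellian contains a set of data, open in the class of Theorem \ref{thm1}, whose solutions converge to nontrivial travelling waves.

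\begin{remark}
The separatrix in Theorem \ref{thm2} lies at energy close to $\kappa^2$, and $\Lambda$ may be as close to $1$ as we like. The orbits at the edge of the flat region are therefore those of a strongly nonlinear pendulum, however small $\kappa$ is. These waves cannot be treated as perturbations of free streaming, which is why Theorem \ref{thm1} is proved for general amplitude.
\end{remark}

\begin{remark}
Flatness and the support condition are real restrictions; see \S\ref{sec:concl}. After enlarging $[h_-,h_+]$ slightly, the support condition is automatic for rearrangements of $f_0$ by maps close to the identity. In particular it holds after a weak external field has acted for a finite time.
\end{remark}

\begin{remark}
The exponents $10/9$ and $1/10$ are chosen for convenience, and we do not claim that they are sharp.
\end{remark}

The proof has three main steps. First, we freeze the potential and the speed at the end of the time interval under consideration, and use action-angle variables for that potential. Related modulated variables appear in \cite{CL,FRS}.

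Second, we measure regularity with $\p_t$ and with a scaling field $Z\approx t\p_t+\p_{\log(\mathrm{period})}$. Both commute with the frozen transport, and under a velocity integral $Z$ becomes essentially $t\p_t$, which commutes with the Poisson equation. Commuting fields were used for Landau damping in \cite{CLN}. The point here is that $t\p_t$ can replace the usual $t\p_x$, which does not survive the inhomogeneity. The error in this replacement is harmless if a $Z$ derivative costs $\min(N,2t)$ times as much as a time derivative at order $N$.

Third, we let the Gevrey radius shrink in time, as in \cite{BM,BMM,GNR}, and estimate the field by a different method in each of four ranges of $N$. The lowest range also determines the speed of the limiting wave.

\subsection{Notation and conventions}

The spaces $H^k_0$ consist of mean-zero functions on $\T$, and $\jap{\cdot,\cdot}$ is the bilinear $L^2(\T)$ pairing. The passing region has two sheets, $\pm v>0$. We write formulas for the upper sheet, and those for the lower one follow from the symmetry $(x,v)\mapsto(-x,-v)$. Integrals in the energy variable and norms on phase space include both sheets.

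Implicit constants are independent of the parameters $T_0,T,\epsilon,N_*$ introduced below, and of all orders of differentiation that are not described as fixed. The notation $\negl$ means that for each $A$ the quantity is at most $C_At^{-A}$ once $t$ is large. Only finitely many $A$ are needed to close the bootstrap. The notation $o(1)$ refers to $T_0\to\infty$. Finally,
\[
\delta=\tfrac1{300},\qquad \ee(t)=\exp(-t^{1/10}).
\]

\section{Proof of Theorem \ref{thm1}}

In this section we reduce the theorem to a lemma and three propositions, which are proved afterwards.

\subsection{Coordinate transform}\label{sec:coord}

We prescribe the data at a large time $T_0$, and choose $\epsilon$ last, depending on $T_0$. By Gronwall's inequality, applied backward in time,
\begin{equation}\label{short}
\norm{f-f_0}_{C^k([1,T_0]\times\T\times\R)}\le C(k,T_0)\,\epsilon\qquad\text{for every }k.
\end{equation}
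Call $T\ge T_0$ \emph{admissible} if there is $c\in\R$ such that
\begin{equation}\label{adm}
\norm{(\p_t+c\p_x)\phi(t)}_{H^1}\le\ee(t)\qquad\text{for }1\le t\le T.
\end{equation}
By \eqref{short}, $T_0$ is admissible. Also \eqref{adm} at $t=T_0$ gives $|c|\lesssim\ee(T_0)$, because $\Phi_0'\ne0$. So the set of admissible times is closed.

Fix an admissible pair $(T,c)$. We pass to the variables $(x-c(t-T_0),v-c)$ without changing notation, and set
\[
\Phi=\phi(T),\qquad\psi=\phi-\Phi,\qquad h=\tfrac12v^2+\Phi(x).
\]
Conservation of energy and of $\norm f_{L^\infty}$ bounds $\rho$ in $L^3$, so $\norm{\psi}_{H^2}\lesssim1$. Integrating \eqref{adm} from $T$ and interpolating,
\begin{equation}\label{psi0}
\norm{\psi_x(t)}_{L^2}\lesssim t\,\ee(t),\qquad\norm{\psi_x(t)}_{L^\infty}\lesssim t\,\ee(t)^{1/2}.
\end{equation}
Fix an open interval $U\supset[h_-,h_+]$ whose closure lies in $(\max\Phi_0,\infty)$. Along characteristics $\dot h=-v\psi_x$. Hence \eqref{short} and \eqref{psi0} show that for $1\le t\le T$ the function $f-F_0(h)$ is supported in a fixed compact subset of $\{h\in U\}$, and that
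\begin{equation}\label{close}
\norm{f(t)-F_0(h)}_{L^\infty}+\norm{\Phi-\Phi_0}_{H^2}=o(1).
\end{equation}
The $H^2$ bound follows from the first bound and the Poisson equation at time $T$.

The period $\Theta(h)=\int_0^{2\pi}dx/V$ has $\Theta'<0$. We use $u=\log\Theta(h)$ as the energy variable, and keep the name $U$ for its range. Put
\[
a=\frac{du}{dh},\qquad\tau(x,u)=\int_0^x\frac{dx'}{V},\qquad\zeta=\p_u\tau-\tau .
\]
Since $\tau(x+2\pi,u)=\tau(x,u)+e^u$, the function $\zeta$ is periodic in $x$. The Vlasov equation becomes
\begin{equation}\label{eq}
\cT f=\cN,\qquad\cT=\p_x+V^{-1}\p_t,\qquad\cN=a\,\psi_x\,\p_uf .
\end{equation}
Our vector fields are
\[
X=\p_t,\qquad Z=(t+\zeta)\p_t+\p_u .
\]
In the gliding coordinates $(x,\vartheta,u)$, where $t=\vartheta e^u+\tau(x,u)$, they read $\cT=\p_x$, $Z=\p_u$ and $X=e^{-u}\p_\vartheta$. Thus $X$ and $Z$ commute with $\cT$, and $[X,Z]=X$. They also commute with the backward shift along frozen orbits,
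\[
(S_yg)(t,x,u)=g(t-\sigma,x-y,u),\qquad\sigma(x,y,u)=\int_{x-y}^x\frac{dx'}V .
\]
Equation \eqref{eq} integrates to
\begin{equation}\label{duh}
f=S_Yf+\int_0^YS_y\cN\,dy .
\end{equation}

A \emph{regular coefficient} $b(t,x,u)$ is a function that is bounded and holomorphic for $u$ in a fixed complex neighbourhood of $\bar U$, and for complex times within $t/2$ of $t$. Its norm $\norm b$ is the supremum there. No smoothness in $x$ is required, and we shrink the neighbourhood finitely many times without comment. The functions $a$, $V^{\pm1}$, $\zeta$, $\sigma/y$ and $(\p_u\sigma/y)^{\pm1}$ are regular coefficients, uniformly in $y$ and $\Phi$. Up to functions independent of time, $\rho$ and the current $J=\int vf\,dv$ have the form $\int b\,(f-F_0)\,du$ with $b$ regular and independent of time. We write $b_0=|aV|^{-1}$ for the coefficient belonging to $\rho$. We also use Amp\`ere's law, $\psi_{xt}=J-\bar J$.

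\subsection{Main energy estimate}

For $\alpha=(n,m)$ let $\Gamma^\alpha=Z^nX^m$ and $N=|\alpha|=n+m$. The weights for the distribution are
\[
R(t)=R_0(2-t^{-\delta}),\qquad M_N=R(t)^NN!^p,\qquad K_N=\min(N,2t),\qquad M_\alpha=M_NK_N^n .
\]
The weights for the field are
\[
\gamma_j=\min(1,j/t),\qquad W_j=M_j\gamma_j^j,\qquad\omega_j=j^p\gamma_j,
\]
with $W_0=1$. Note that $W_j/W_{j-1}\approx\omega_j$. The field is measured by
\[
E_j=\norm{\p_t^j\psi_x}_{L^2}/W_j,\qquad E_j^\infty=\norm{\p_t^j\psi_x}_{L^\infty}/W_j .
\]
On phase space, $\norm{\cdot}$ denotes the $L^2(dx\,dv)$ norm on $\{u\in U\}$.

\begin{lemma}[Short times]\label{lem:short}
There are $A_0,R_0\ge1$, independent of $T_0$, such that for small $\epsilon$ we have $\norm{\Gamma^\alpha f(t)}\le A_0M_\alpha(t)$ in two cases: $t=T_0$ with $\alpha$ arbitrary, and $1\le t\le T_0$ with $|\alpha|\le4T_0$. Moreover $|\p_u^nF_0|\le A_0R_0^nn!^p$.
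\end{lemma}

Fix any integer $N_*\ge4T$. For $t_1\in[T_0,T]$, the bootstrap hypothesis is
\begin{itemize}
\item[(H)] $\norm{\Gamma^\alpha f(t)}\le2A_0M_\alpha(t)$ for $T_0\le t\le t_1$ and $|\alpha|\le N_*$.
\end{itemize}
For $t<T_0$ we use Lemma \ref{lem:short} in place of (H), and read $N_*$ as $4T_0$. Applying $\Gamma^\alpha$ to \eqref{eq} gives
\begin{equation}\label{comm}
(\p_t+v\p_x-\phi_x\p_v)\Gamma^\alpha f=V\cS_\alpha,\qquad\cS_\alpha=\Gamma^\alpha\cN-a\psi_x\p_u\Gamma^\alpha f .
\end{equation}

\begin{proposition}[Transport]\label{prop:T}
Assume (H). For $\sqrt{T_0}\le t\le t_1$ and $1\le N=|\alpha|\le N_*$,
\begin{align}
\norm{\cS_\alpha}&\lesssim Nt\,M_\alpha\max_{j\le N}E_j^\infty,\label{T1}\\
\norm{\cS_\alpha}&\lesssim M_\alpha\Big(Nt^{-2}+t\sum_{0\le d\le N/2}2^{-d}E_{N-d}\Big)\qquad\text{if }N\ge\sqrt t.\label{T2}
\end{align}
\end{proposition}

\begin{proposition}[Reaction]\label{prop:R}
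Assume (H). For $T_0\le t\le t_1$,
\begin{align}
E_j^\infty(t)&=\negl&&\text{uniformly for }0\le j\le t^{8/9},\label{R1}\\
\int_{t-1}^tE_j(s)\,ds&\lesssim j\,t^{-2-2\delta}&&\text{for }\tfrac14t^{8/9}\le j\le t,\label{R2}\\
E_j(t)&\lesssim j\,t^{-2-2\delta}&&\text{for }t\le j\le N_*.\label{R3}
\end{align}
\end{proposition}

These propositions close (H). For $N\ge1$ the function $\Gamma^\alpha f$ has compact support in $U$, so \eqref{comm} gives $\frac d{dt}\norm{\Gamma^\alpha f}\lesssim\norm{\cS_\alpha}$. We claim that, on average in time,
\[
\norm{\cS_\alpha(s)}\lesssim Ns^{-1-2\delta}M_\alpha(s).
\]
For $N\le s^{8/9}$ this holds pointwise, by \eqref{T1} and \eqref{R1}. For $N\ge2s$ it holds pointwise, by \eqref{T2} and \eqref{R3}. In between, it holds after integration over unit intervals, by \eqref{T2}, \eqref{R2} and \eqref{R3}; on such intervals $M_\alpha$ varies by a bounded factor. Since $\p_sM_\alpha\gtrsim Ns^{-1-\delta}M_\alpha$, we conclude that
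\[
\norm{\Gamma^\alpha f(t)}\le(A_0+CT_0^{-\delta})M_\alpha(t).
\]
For $N=0$, the norm is controlled by $\norm f_{L^\infty}$, and we may take $A_0$ larger than this bound. Only finitely many $\alpha$ are involved, so by continuity (H) holds with $t_1=T$.

\begin{proposition}[Coordinate system controls]\label{prop:C}
If (H) holds with $t_1=T$, there is a speed $c'$ for which \eqref{adm} holds with $\frac12\ee(t)$ in place of $\ee(t)$.
\end{proposition}

Thus the set of admissible times is also open, and every $T\ge T_0$ is admissible.

\subsection{Conclusion of proof}

Let $c_\infty$ be a limit point of the speeds as $T\to\infty$. Then \eqref{adm} holds for all $t\ge1$ with $c=c_\infty$. We work in this frame. Estimate \eqref{close} gives \eqref{main1}. As in \eqref{psi0}, $\phi(t)$ has a limit $\Phi_\infty$, and
\[
\norm{\phi(t)-\Phi_\infty}_{C^1}\lesssim t\,\ee(t)^{1/2}.
\]
By \eqref{sup} below, $\p_vf$ grows at most polynomially. Hence the time derivative of $f(t)\circ\Psi^{t-T_0}$ is $O(t^C\ee(t)^{1/2})$. This proves \eqref{main2}, after we shift time back by $T_0$ and take $T_0$ large.

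The limit $f_\infty$ is constant for energies below $U$, and $\Theta'\ne0$ on $U$. By the Riemann--Lebesgue lemma, $f(t)$ converges weakly to the orbit average $F_\infty$ of $f_\infty$. The Poisson equation passes to the limit. Finally, Lemma \ref{lem:F} with $t=T\to\infty$ gives profiles that are bounded in every $C^k$ and converge weakly to $F_\infty$. So $F_\infty$ is smooth. \qed

\section{Growth mechanism and properties of the norm}

\subsection{A formal toy model}

This paragraph is motivation only. A field of frequency $\omega$ at time $t$ interacts with the oscillating part of $f$ and produces an echo after a delay of about $t/\omega$. Each echo can amplify by a power of $t$. At order $N$ our weights see the frequency $\omega_N$, and the loss of radius erases the past after a time $t^{1+\delta}/N$. For $N\le t^{8/9}$ this memory is shorter than the delay, so no cascade can form and only the linear response matters. For larger $N$ the frequency is high enough that velocity averaging makes each echo weak.

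\subsection{Basic properties of the weights}

We use repeatedly that $M_{N-r}\le(e/N)^{pr}M_N$ and $K_{N+1}^n\lesssim K_N^n$. We also use the identities
\[
XZ^n=(Z+1)^nX,\qquad\p_u=Z-(t+\zeta)X,\qquad[Z^n,\p_u]=\sum_{r=1}^n\binom nr\zeta_r\,XZ^{n-r}.
\]
Here $\zeta_r=-(\p_u-1)^{r-1}\p_u\zeta$, so $|\zeta_r|\le C^rr!$. Under (H), the first identity gives $\norm{X\Gamma^\alpha f}\lesssim M_{N+1}K_N^n$. The third then gives
\begin{equation}\label{cu}
\norm{[\Gamma^\alpha,\p_u]f}\lesssim\sum_{r=1}^n(Cn)^rM_{N+1-r}K_N^{n-r}\lesssim NM_\alpha .
\end{equation}
Therefore, for $N<N_*$,
\begin{equation}\label{du}
\norm{\p_u\Gamma^\alpha f}+\norm{\Gamma^\alpha\p_uf}\lesssim t\,M_{N+1}K_N^n .
\end{equation}

The next two lemmas exchange $Z$ and $t\p_t$ with no loss of radius. Both rest on the flow of $Z$, which is
\[
(t,u)\mapsto(t_\lambda,u+\lambda),\qquad t_\lambda=e^\lambda(t-\tau(x,u))+\tau(x,u+\lambda).
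\]

\begin{lemma}\label{lem:B}
Let $b(x,u)$ be a regular coefficient and $w=w(t,x)$. For large $t$,
\[
|\Gamma^\alpha(bw)|\lesssim\norm b\,M_\alpha\gamma_N^m\sum_{d=0}^n2^{-d}\,\frac{|\p_t^{N-d}w|}{W_{N-d}} .
\]
\end{lemma}

\begin{proof}
We have $\Gamma^\alpha(bw)=\p_\lambda^n\big[b(x,u+\lambda)(\p_t^mw)(t_\lambda,x)\big]_{\lambda=0}$. The factor multiplying $\p_t^{N-d}w$ is $n!/(n-d)!$ times the coefficient of $\lambda^d$ in
\[
b(x,u+\lambda)\Big(\frac{t_\lambda-t}\lambda\Big)^{n-d}.
\]
For small complex $\lambda$ we have $|t_\lambda-t|\le|\lambda|(t+C)(1+C|\lambda|)$. Cauchy's estimate on a circle of radius comparable to $d/n$ bounds the factor by $C\norm b(t+C)^{n-d}(Cn^2)^d/d!$. Also $W_{N-d}\le M_N(e/N)^{pd}\gamma_N^{N-d}$. It is therefore enough to bound
\[
\sum_{d=0}^n\Big(\frac{(t+C)\gamma_N}{K_N}\Big)^{n-d}\frac1{d!}\Big(\frac{Cn^2}{K_NN^p}\Big)^d .
\]
If $N\le2t$, the first ratio is at most $1+C/t$ and the second is at most $C$, so the sum is bounded. If $N\ge2t$, the first ratio is at most $3/4$, and the sum is at most $(3/4)^ne^{Cn/t}\le1$.
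\end{proof}

\begin{lemma}\label{lem:A}
Let $b$ be a regular coefficient, and let $g(t,x,u)$ have compact support in $U$. Then
\[
\p_t^j\int bg\,du=t^{-j}\sum_{|\alpha|\le j}\int b_\alpha\Gamma^\alpha g\,du,\qquad\sum_{|\alpha|\le j}2^{j-|\alpha|}\norm{b_\alpha}M_{|\alpha|}j^n\lesssim\norm b\,M_jj^j .
\]
The $b_\alpha$ are independent of time if $b$ is. The inequality holds for any value $R\ge1$ of the radius.
\end{lemma}

\begin{proof}
Let $\lambda=\log(1+\xi)$. Then $t^j\p_t^j\int bg\,du$ is the $j$-th derivative at $\xi=0$ of
\[
\int(bg)(e^\lambda t,x,u+\lambda)\,du .
\]
Write $e^\lambda t=t_\lambda+\varsigma$, where $\varsigma=e^\lambda\tau(x,u)-\tau(x,u+\lambda)=O(\xi)$. As a Taylor series,
\[
g(t_\lambda+\varsigma,x,u+\lambda)=\sum_{n,m}\frac{\lambda^n\varsigma^m}{n!\,m!}Z^nX^mg .
\]
So, with $d=j-n-m$, the function $b_\alpha$ is $j!/(n!m!)$ times the coefficient of $\xi^d$ in
\[
b(e^\lambda t,x,u+\lambda)(\lambda/\xi)^n(\varsigma/\xi)^m .
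\]
Cauchy's estimate on a circle of radius comparable to $d/j$, with $j!/n!\le j^{m+d}$, gives
\[
\norm{b_\alpha}\lesssim\norm b\,\frac{(Cj)^m}{m!}\,\frac{(Cj^2)^d}{d!}.
\]
The sum in the statement is thus at most a constant times
\[
\norm bM_jj^j\sum_{m,d}\frac{C^m(Cj^{1-p})^d}{m!\,d!}. \qedhere
\]
\end{proof}

\subsection{Lossy estimates}

Assume (H) and $\sqrt{T_0}\le t\le t_1$. We use Lemma \ref{lem:A} for $j\le t$. For $j>t$ and $b$ independent of time, we use the bound on $X^jf$ directly. This gives
\begin{equation}\label{mom}
\Big\lVert\p_t^j\int b\,(f-F_0)\,du\Big\rVert_{L^2}\lesssim\norm b\,W_j\qquad(j\le N_*).
\end{equation}
By the Poisson equation and Amp\`ere's law,
\begin{equation}\label{triv}
\norm{\p_t^j\psi}_{H^2}\lesssim W_j,\qquad E_j^\infty\lesssim1,\qquad E_j\lesssim\omega_j^{-1}\ \ (j\ge2).
\end{equation}
For $j\ge t$ the last bound reads $E_j\lesssim j^{-p}\le jt^{-1-p}$, which proves \eqref{R3}.

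At low orders we can do much better. Put
\[
N_t=\lceil t^{1/9}\rceil,\qquad I_t=[t-t^{3/4},t],\qquad\nu=2N_t^2t^{-3/4}\approx t^{-19/36}.
\]
The function $\ee$ varies by a bounded factor on $I_t$.

\begin{lemma}\label{lem:Mar}
Let $w$ take values in a Banach space, with $\sup_{I_t}\norm{w^{(N_t)}}\le B_1(CN_t^{p+1}/t)^{N_t}$. For large $t$ and $k\le N_t$,
\[
\sup_{I_t}\norm{w^{(k)}}\lesssim\nu^k\Big(\sup_{I_t}\norm w+B_1e^{-N_t}\Big).
\]
\end{lemma}

\begin{proof}
Subtract the Taylor polynomial of degree $N_t-1$. Since $t^{3/4}N_t^p/t\to0$, the $k$-th derivative of the remainder is at most $\nu^kB_1e^{-N_t}$. Apply Markov's inequality to the polynomial: on an interval $I$, a polynomial $P$ of degree at most $N$ satisfies $\sup\norm{P'}\le2N^2|I|^{-1}\sup\norm P$.
\end{proof}

We apply the lemma to $\p_t\psi_x$, using \eqref{adm} and \eqref{triv}:
\begin{equation}\label{low}
\norm{\p_t^k\psi_x(t)}_{L^2}\lesssim\nu^{k-1}\ee(t)\qquad(1\le k\le N_t).
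\end{equation}
Interpolation with \eqref{triv}, together with $W_j\ge t^{-j}$ and \eqref{psi0}, yields
\begin{equation}\label{low2}
E_j^\infty=\negl\qquad\text{uniformly for }0\le j\le t^{1/12}.
\end{equation}

\section{The dispersion operator}\label{sec:lin}

\begin{lemma}\label{lem:K}
Suppose that $\Phi$ is continuous, that $F'$ is smooth, and that $c_1\le h-\Phi\le1/c_1$ and $|h|\le1/c_1$ on the support of $F'$. There is $r_0(c_1)>0$ such that the following hold.
\begin{itemize}
\item[(i)] For $\im\omega\ge0$ and $|\omega|\ge r>0$, the operator $\cK(\omega)$ is continuous in $\omega$, and
\[
\norm{\p_\omega^k\cK(\omega)}_{H^1\to L^2}\lesssim_{k,r}|\omega|^{-1}\norm{F'}_{C^{k+2}} .
\]
\item[(ii)] For $|\omega|\le r_0$, $\cK(\omega)$ is holomorphic and bounded on $L^2$, and $\cK(\omega)^T=\cK(-\omega)$.
\item[(iii)] In these norms, with $k=0$, $\cK(\omega)$ is uniformly continuous on bounded sets of $(F',\Phi)\in C^2\times C^0$, uniformly in $\omega$.
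\end{itemize}
The range of $\cK(\omega)$ consists of mean-zero functions.
\end{lemma}

\begin{proof}
Integrating along orbits,
\[
\cK(\omega)w(x)=\int_0^\infty\mathsf k(\omega,x,y)\,w'(x-y)\,dy,\qquad\mathsf k=\int F'V^{-1}e^{i\omega\sigma}dh .
\]
We have $|\p_h\sigma|\approx y$ and $|\p_h^l\sigma|\lesssim y$. Integration by parts in $h$ gives $|\p_\omega^k\mathsf k|\lesssim y^k(1+|\omega|y)^{-k-2}$, which proves (i). For (ii) use
\[
(\cA-i\omega)^{-1}\cA w=w+\frac{i\omega}{1-e^{i\omega\Theta}}\int_0^{2\pi}e^{i\omega\sigma}(w/V)(x-y)\,dy ,
\]
and the antisymmetry of $\cA$ in $L^2(dx/|V|)$. If two pairs $(F',\Phi)$ are at distance $\varrho$, their kernels $\mathsf k$ differ by at most
\[
C\min\big(\varrho(1+|\omega|y),(1+|\omega|y)^{-2}\big).
\]
Together with the formula above, this proves (iii). The last claim holds because $\int\cA g\,dx/|V|=0$ for every $g$.
\end{proof}

Since $(-\p_x^2)^{-1}$ is trace class on $L^2_0$, the determinant $D$ is holomorphic and even for $|\omega|\le r_0$, and depends continuously on $(F,\Phi)$. We recall that $\det(1+A)\,(1+A)^{-1}$ extends to an entire function of the trace class operator $A$, bounded on bounded sets \cite{Sim}.

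Let $\rho_F=\int F(\frac12v^2+\Phi)\,dv$, and define the residual
\[
\mathsf r=-\Phi''-(\rho_F-\bar\rho_F).
\]
The orbit average of $\Phi'$ is zero, so $\cK(0)\Phi'=\p_x\rho_F$. Hence
\begin{equation}\label{ker}
L(0)\Phi'=\mathsf r' .
\end{equation}
Write $L(\omega)=\sum_k(-i\omega)^kL_k$. Then $L_0$ is symmetric, $L_1$ is antisymmetric, and $\norm{L_k}_{H^1\to H^{-1}}\le C^{k+1}$. For $w(t,x)$ vanishing in the distant past, the time-dependent form of $L$ is
\[
\cL w=-w_{xx}-\cK_{[0,\infty)}w,\qquad\cK_Iw=\int_I\int b_0a\,F_u\,S_yw_x\,du\,dy .
\]

\begin{lemma}\label{lem:res}
Assume (S). Let $(F,\Phi)$ be sufficiently close to $(F_0,\Phi_0)$ in $C^3\times H^2$, with $F'$ supported in a fixed compact subset of $U$.
\begin{itemize}
\item[(i)] There are a number $z$ with $|z|\lesssim\norm{\mathsf r}_{H^{-1}}$ and an operator kernel $\cM(s)$ supported in $s\ge0$ such that
\[
(\p_t^2+z)w=-\cM*\big((1+\p_t)^4\cL w\big)
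\]
for all smooth mean-zero $w$ with compact support in time. For every $A$ we have $\norm{\cM(s)}_{L^2\to H^2}\lesssim(1+s)^{-A}$, with a constant depending on finitely many derivatives of $F$.
\item[(ii)] If $w_1,w_2\in H^1_0$ and $\jap{w_1,\Phi'}=0$, then
\[
\norm{w_1}_{H^1}+\norm{w_2}_{H^1}\lesssim\norm{L_0w_2}_{H^{-1}}+\norm{L_0w_1+L_1w_2}_{H^{-1}}+|\jap{\Phi',L_1w_1+L_2w_2}| .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) By Rouch\'e's theorem and evenness, $D=(\omega^2-z)D_1$ on a fixed disc, with $|z|$ small and $|D_1|\approx1$. So $(\omega^2-z)L(\omega)^{-1}$ is holomorphic and bounded there, both from $H^{-2}$ to $L^2$ and from $L^2$ to $H^2$. Evaluating at $\omega=0$ and using \eqref{ker} bounds $z$.

On the part of the closed upper half-plane outside the half-sized disc, $L$ is uniformly invertible, by (S) and Lemma \ref{lem:K}. Thus
\[
(\omega^2-z)(\omega+i)^{-4}L(\omega)^{-1}
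\]
is holomorphic for $\im\omega>0$ and is $O((1+|\omega|)^{-2})$. The same bound holds for all its derivatives on the real axis. Let $\cM$ be its inverse Fourier transform. The identity follows by taking Laplace transforms in time.

(ii) By continuity it suffices to treat $(F_0,\Phi_0)$. Since $L_0$ is Fredholm, it suffices to show that $w_1=w_2=0$ when the right side vanishes. Let $\Pi$ be the projection onto $\ker L_0$. The Schur complement of $L$ on this kernel is $-i\omega\,\Pi L_1\Pi+O(\omega^2)$, so (S) gives $\dim\ker L_0\le2$.

If the dimension is one, the vanishing of the third term lets us solve $L_0w_0=-L_1w_1-L_2w_2$. Then
\[
L(\omega)(w_2-i\omega w_1-\omega^2w_0)=O(\omega^3).
\]
As $L^{-1}=O(\omega^{-2})$, we get $w_2=0$. Then $w_1\in\ker L_0$, and so $w_1=0$.

If the dimension is two, (S) implies that $\Pi L_1\Pi$ is invertible. The first two terms give $w_2=0$ and $w_1\in\ker L_0$. A nondegenerate antisymmetric form on a plane vanishes only on parallel vectors, so the third term gives $w_1=0$.
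\end{proof}

\section{Transport}

We prove Proposition \ref{prop:T}. By the Leibniz rule,
\[
\cS_\alpha=a\psi_x[\Gamma^\alpha,\p_u]f+\sum_{\beta<\alpha}\binom\alpha\beta\,\Gamma^{\alpha-\beta}(a\psi_x)\,\Gamma^\beta\p_uf .
\]
The first term is $O(NM_\alpha E_0^\infty)$, by \eqref{cu}. By Lemma \ref{lem:B} and \eqref{du}, the terms with $|\alpha-\beta|=i$ contribute at most a constant times
\begin{equation}\label{leib}
t\,M_\alpha\binom Ni^{1-p}(N-i+1)^p\max_{j\le i}E_j^\infty .
\end{equation}
We have $\binom Ni\ge N2^{i-1}/i$ for $1\le i\le N/2$, and $\binom Ni\ge2^{N-i}$ for $i\ge N/2$. Hence
\[
\sum_{i=1}^N\binom Ni^{1-p}(N-i+1)^p\lesssim N,
\]
which proves \eqref{T1}. With \eqref{du}, \eqref{triv} and \eqref{low2}, it follows that
\begin{equation}\label{crude}
\norm{\Gamma^\alpha\cN}\lesssim t(N+1)^pM_\alpha\quad(N<N_*),\qquad\norm{\Gamma^\beta\cN}=\negl\quad(\beta\text{ fixed}).
\end{equation}

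Now let $N\ge\sqrt t$. The first term and the terms with $i<100$ are $O(Nt^{-2}M_\alpha)$, by \eqref{low2}. For $100\le i\le N-100$, the sum of \eqref{leib} is $O(tN^{-8}M_\alpha)$.

It remains to treat $|\beta|<100$. For fixed $\beta$, \eqref{crude} shows that $\p_x\Gamma^\beta f=\Gamma^\beta\cN-V^{-1}X\Gamma^\beta f$ is bounded in $L^2$. So $\Gamma^\beta f$ is bounded in $L^\infty_xL^2_u$, and
\[
\norm{\Gamma^\beta\p_uf}_{L^\infty_xL^2_u}\lesssim t .
\]
We estimate the other factor in $L^2_xL^\infty_u$ by Lemma \ref{lem:B}, and use $\binom N{|\beta|}M_{N-|\beta|}\le M_N$. The result is $tM_\alpha\sum_d2^{-d}E_{N-d}$. The terms with $d>N/2$ are negligible, and \eqref{T2} follows. \qed

\medskip
We record a pointwise bound for later use. There is an absolute exponent $C_0$ such that
\begin{equation}\label{sup}
\norm{\Gamma^\alpha f(t)}_{L^\infty}\lesssim t^{C_0}M_\alpha(t)\qquad\text{for }|\alpha|\le t .
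\end{equation}
Indeed, $\norm g_{L^\infty}\lesssim\norm{\p_ug}+\norm{\p_u\p_xg}$ if $g$ has compact support in $U$. Take $g=\Gamma^\alpha f$, substitute $\p_x=\cT-V^{-1}X$ and $\p_u=Z-(t+\zeta)X$, and use (H) and \eqref{crude} up to order $N+2$. By \eqref{sup} and \eqref{low2}, we also have $\Gamma^\beta\cN=\negl$ in $L^\infty$ for fixed $\beta$.

\section{Reaction}

It remains to prove \eqref{R1} for $j\ge t^{1/12}$, and \eqref{R2}. We fix $t\in[T_0,t_1]$ and use $s$ for the running time.

\subsection{The current profile}

We say that a function $G$ on $[t/2,t]\times\T\times U$ belongs to $\cC$ if
\[
|\Gamma^\beta G|\le t^{C}M_{|\beta|}(t)\,|\beta|^n\qquad\text{for }\beta=(n,m),\ |\beta|\le t^{9/10}.
\]
The exponent $C$ may depend on how $G$ is constructed, but not on $t$. Define
\[
\sP g(s)=\int_0^1g(s-\vartheta e^u)\,d\vartheta,\qquad\sQ g(s)=e^u\int_0^1(1-\vartheta)\,g(s-\vartheta e^u)\,d\vartheta .
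\]
The operator $\sP$ commutes with $X$, $Z$ and $\cT$. The operator $\sQ$ commutes with $X$, and satisfies $Z\sQ=\sQ(Z+1)$ and $1-\sP=X\sQ$.

By \eqref{sup}, $f$ belongs to $\cC$, with room to spare in the ranges of $s$ and $\beta$. The same is then true after applying a fixed number of the operators $X,Z,\p_u,\sP,\sQ$, since each costs only a power of $t$.

\begin{lemma}\label{lem:F}
There is a profile $F(u)\in\cC$, equal to $F_0$ outside a fixed compact subset of $U$, with the following properties.
\begin{itemize}
\item[(i)] For each fixed $k$, $\norm F_{C^k}\lesssim1$ and $\norm{F-F_0}_{C^k}=o(1)$.
\item[(ii)] For each fixed $q$ we can write $f-F=X^qG_q+H_q$, with $G_q,H_q\in\cC$ compactly supported in $U$. For each fixed $\beta$, $|\Gamma^\beta G_q|\lesssim t^{C_0}$ and $\Gamma^\beta H_q=\negl$.
\item[(iii)] For each regular coefficient $b$, both $\int b(f-F)\,du$ and $\int b\,\p_sf\,du$ are $\negl\norm b$, uniformly on $[t/2,t]\times\T$.
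\end{itemize}
\end{lemma}

\begin{proof}
Let $\vartheta_0=t/\max_Ue^u$ and $F(u)=(\sP f)(\vartheta_0e^u,0,u)$. This involves only times in $[t/C,t]$. The curve $u\mapsto(\vartheta_0e^u,0,u)$ is an orbit of $Z$, so
\[
\p_u^nF=(\sP Z^nf)(\vartheta_0e^u,0,u).
\]
Hence $F\in\cC$ by \eqref{sup}, again with room to spare. By \eqref{duh},
\[
X\sP f=e^{-u}\int_0^{2\pi}S_y\cN\,dy,\qquad\cT\sP f=\sP\cN .
\]
So the time and space derivatives of $Z^n\sP f$ are $\negl$ for fixed $n$. It follows that $\Gamma^\beta(\sP f-F)=\negl$ for fixed $\beta$. In particular (H) bounds $\p_u^nF$ in $L^2$. Interpolation with \eqref{close} gives (i).

For (ii), take $G_q=\sQ^q(f-F)$ and $H_q=(1-(1-\sP)^q)(f-F)$. The latter is a polynomial in $\sP$ applied to $\sP f-F$.

For (iii), note that $X=(s+\zeta)^{-1}(Z-\p_u)$, and therefore
\begin{equation}\label{ibp}
\int b\,Xg\,du=\int\frac b{s+\zeta}\,Zg\,du+\int\p_u\Big(\frac b{s+\zeta}\Big)g\,du .
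\end{equation}
Apply this $q$ times to $X^qG_q$, using $ZX^k=X^k(Z-k)$. The result is $O(t^{C_0-q})$, and $q$ is arbitrary. The same argument applies to $X^{q+1}G_q$.
\end{proof}

By the Poisson equation, the residual of $(F,\Phi)$ is
\begin{equation}\label{resid}
\mathsf r=\big(\rho(t)-\rho_F-\bar\rho+\bar\rho_F\big)+\psi_{xx}(t).
\end{equation}
So $\norm{\mathsf r}_{H^{-1}}=\negl$, and Lemma \ref{lem:res} applies with $z=\negl$.

\subsection{Intermediate orders: proof of \eqref{R1}}

Let $t^{1/12}\le j\le t^{8/9}$, and put
\[
\ell=t/j,\qquad Y=t^{2\delta}\ell .
\]
Since $\frac89p=\frac{80}{81}\le1-3\delta$, we have
\begin{equation}\label{scales}
\ell\ge t^{1/9},\qquad\ell\,\omega_j=j^p,\qquad Y(1+\omega_j)\lesssim t^{1-\delta}.
\end{equation}
Below, $k$ is an order within a fixed distance of $j$, and $W_k$ means $W_k(t)$. For $t-s\lesssim\ell$ we have $(t/s)^k\lesssim1$, and so $W_k(s)\lesssim W_k$.

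\begin{lemma}\label{lem:bil}
Fix $r$ and $A$, and let $G\in\cC$ have compact support in $U$. There is a fixed $i_1$ such that for regular $b$, $0\le y\le Y$ and $s\in[t-\ell,t]$,
\[
\Big|\p_s^k\int b\,S_y(\p_t^r\psi_x\,G)\,du\Big|\lesssim\norm b\,W_k\Big((1+\omega_j)^r\max_{|\beta|\le i_1}\norm{\Gamma^\beta G}_{L^\infty}+t^{-A}\Big).
\]
\end{lemma}

\begin{proof}
We use Lemma \ref{lem:A} and the fact that $S_y$ commutes with $\Gamma^\alpha$. Expand $\Gamma^\alpha(\p_t^r\psi_x\,G)$ by the Leibniz rule, and bound the field by Lemma \ref{lem:B} and \eqref{triv}. Orders $N=|\alpha|<k/2$ contribute $t^C2^{-k/2}W_k$, which is negligible.

For $N\ge k/2$ we compare each term with $M_Nk^n$. Terms with at most $i_1$ derivatives on $G$ give the first term in the statement, because the $r$ extra time derivatives cost $(N+r)^{pr}\gamma_{N+r}^r\lesssim\omega_j^r$. Terms with at most $i_1$ derivatives on the field are $\negl$, by \eqref{low2}. The remaining terms sum to at most $t^CN^{1-i_1(p-1)}$, which is below $t^{-A}$ if $i_1$ is large.
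\end{proof}

Insert \eqref{duh} into the Poisson equation. Up to a function independent of $s$,
\begin{equation}\label{local}
-\psi_{xx}-\cK_{[0,\ell]}\psi=\underbrace{\int b_0S_Y(f-F_0)\,du}_{\Sigma_1}+\underbrace{\cK_{[\ell,Y]}\psi}_{\Sigma_2}+\underbrace{\int_0^Y\!\!\int b_0a\,S_y\big(\psi_x\p_u(f-F)\big)\,du\,dy}_{\Sigma_3}.
\end{equation}
We claim that
\begin{equation}\label{claim}
\p_s^k\Sigma_i=\negl W_k\qquad\text{on }[t-\ell,t]\times\T,\quad i=1,2,3.
\end{equation}

\emph{The free term.} The term $\Sigma_1$ involves only times before $t-Y/C$. For $N\ge k/2$,
\[
\big(R(t-Y/C)/R(t)\big)^N\le\exp(-t^\delta/C').
\]
So \eqref{claim} follows from Lemma \ref{lem:A} and \eqref{sup}.

\emph{The distant linear response.} For any $w(s,x)$ we have $\p_uS_yw=-\p_u\sigma\,S_y\p_tw$. Integrating by parts $q$ times,
\begin{equation}\label{far}
\p_s^q\int b_0aF_u\,S_yw\,du=y^{-q}\sum_{l\le q}\int b_l\,\p_u^{l+1}F\,S_yw\,du,
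\end{equation}
with uniformly regular coefficients $b_l$. Apply Lemma \ref{lem:bil} at order $k-q$, and integrate over $y\ge\ell$. By \eqref{scales},
\[
|\p_s^k\Sigma_2|\lesssim\ell^{1-q}W_{k-q}\lesssim t\,j^{-pq}W_k .
\]
Since $q$ is arbitrary, this proves \eqref{claim} for $\Sigma_2$.

\emph{The echoes.} Write $\p_u(f-F)=X^qG+\p_uH_q$, where $G=\p_uG_q$. The contribution of $\p_uH_q$ is negligible, by Lemma \ref{lem:bil}. In the other contribution we apply \eqref{ibp} $q$ times. Each $u$ derivative that falls on $S_y\psi_x$ produces a factor $y$ and a time derivative. We obtain
\[
\int b_0a\,S_y(\psi_xX^qG)\,du=t^{-q}\sum_{r,l\le q}y^r\int b_{r,l}\,S_y(\p_t^r\psi_x\,Z^lG)\,du,
\]
with uniformly regular coefficients $b_{r,l}$. For fixed $\beta$ we have $|\Gamma^\beta Z^lG|\lesssim t^{C_0+1}$. Lemma \ref{lem:bil} and \eqref{scales} bound the $k$-th derivative of this expression by $t^{C_0+1-\delta q}W_k$. Integrating in $y$ costs at most a factor $t$. This completes the proof of \eqref{claim}.

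\emph{Inverting the linear operator.} Choose $C_1$ with $\sigma\le C_1y$. Let $\chi_1$ be a smooth cutoff which equals $1$ on $(-\infty,C_1+1]$ and vanishes beyond $C_1+2$. For a fixed $q\ge2$ put
\[
w(s)=\chi_1\big((t-s)/\ell\big)\,\p_s^{j-2-q}\psi(s)\qquad(s\le t).
\]
Extend $w$ smoothly past $t$ with compact support. By causality, the choice of extension plays no role. Lemma \ref{lem:res}(i) gives
\begin{equation}\label{inv}
\p_t^j\psi(t)+z\,\p_t^{j-2}\psi(t)=-\int_{-\infty}^t\cM(t-s)\,(1+\p_s)^4\p_s^q\cL w(s)\,ds .
\end{equation}
For $s\in[t-\ell,t]$ and $0\le l\le4$, equation \eqref{local} gives
\[
\p_s^{q+l}\cL w=\p_s^{j-2+l}(\Sigma_1+\Sigma_2+\Sigma_3)-\p_s^q\cK_{[\ell,\infty)}\p_s^lw .
\]
The first term is $\negl W_j$, by \eqref{claim}. By \eqref{far} and \eqref{triv}, the second is
\[
O(t^C\ell^{-q}W_{j-q})=O(t^Cj^{-pq}W_j),
\]
with $C$ independent of $q$. Given $A$, we fix $q$ so that this is $O(t^{-A}W_j)$.

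For $s\le t-\ell$ we have $\norm{(1+\p_s)^4\p_s^q\cL w}_{L^2}\lesssim t^{C(q)}W_j$. This loss is absorbed by the decay of $\cM$, since $\ell\ge t^{1/9}$. Finally $z=\negl$ and $W_{j-2}\lesssim t^2W_j$. So \eqref{inv} gives $\norm{\p_t^j\psi(t)}_{H^2}\lesssim t^{-A}W_j$, which proves \eqref{R1}.

\subsection{High orders: proof of \eqref{R2}}

We need the following form of the velocity averaging lemma of \cite{GLPS}.

\begin{lemma}\label{lem:av}
Let $|I|=1$, let $b(x,u)$ be regular, and let $g$ be supported in a fixed compact subset of $U$. Then
\[
\Big\lVert\int bg\,du\Big\rVert_{H^{1/2}(I;L^2(\T))}\lesssim\norm b\big(\norm g_{L^2(I;L^2)}+\norm{\cT g}_{L^2(I;L^2)}\big).
\]
\end{lemma}

\begin{proof}
Extend $g$ outside $I$ by solving $\cT g=0$, and multiply by a cutoff in time. The energy inequality shows that this increases the right side by at most a constant factor. After a Fourier transform in time, Duhamel's formula in $x$ and Minkowski's inequality reduce the claim to the bound
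\[
\Big\lVert\int b\,e^{i\omega\tau(x,u)}g_0(u)\,du\Big\rVert_{L^2(0,2\pi)}\lesssim\norm b\,(1+|\omega|)^{-1/2}\norm{g_0}_{L^2}.
\]
Insert a smooth cutoff in $u$. The phase $\tau(x,u)-\tau(x',u)$ has $u$ derivative of size $|x-x'|$, and its higher derivatives are $O(|x-x'|)$. So the kernel of $TT^*$ is $O(\norm b^2(1+|\omega||x-x'|)^{-2})$, and Schur's test applies.
\end{proof}

Let $\frac14t^{8/9}\le j\le t$ and $I=[t-1,t]$. For $j/3\le|\alpha|\le j$, the estimates \eqref{T2}, \eqref{triv}, \eqref{du} and \eqref{psi0} give
\[
\norm{\Gamma^\alpha\cN}\lesssim(1+t/\omega_j)M_\alpha\qquad\text{on }I.
\]
Let $k\in\{j-2,j-1\}$. Expand $\p_s^kJ$ by Lemma \ref{lem:A}, and apply Lemma \ref{lem:av} to each $\Gamma^\alpha(f-F_0)$. Orders below $j/3$ are negligible by \eqref{crude}, and the factor $(t/s)^k$ is uniformly Lipschitz on $I$. Hence
\[
\norm{\p_s^kJ}_{H^{1/2}(I;L^2)}\lesssim(1+t/\omega_j)W_k .
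\]
Now apply $\norm{w'}_{L^2(I)}^2\lesssim\norm w_{H^{1/2}(I)}\norm w_{H^{3/2}(I)}$ to $w=\p_s^{j-2}J$, and use Amp\`ere's law. This gives
\[
\int_IE_j\,ds\lesssim(1+t/\omega_j)\,\omega_j^{-3/2}.
\]
Since $\omega_j\gtrsim t^{71/81}$, the right side is $O(t^{-193/162})$. On the other hand $jt^{-2-2\delta}\gtrsim t^{-10/9-2\delta}$, which is larger. This proves \eqref{R2} and completes the proof of Proposition \ref{prop:R}. \qed

\section{Coordinate system controls}

We prove Proposition \ref{prop:C}. By \eqref{low} the field varies slowly, while every particle in the support of $\p_uf$ has an orbital frequency bounded away from zero. We use this gap to derive an approximate differential equation for $\psi$.

Fix $t\in[T_0,T]$, and take $F$ from Lemma \ref{lem:F}. Since $\psi(T)=0$, part (iii) of that lemma and \eqref{resid} give
\begin{equation}\label{H2}
\norm{\psi_{xx}(t)}_{L^2}\le\int_t^T\norm{\p_s\rho}_{L^2}\,ds=\negl,\qquad\norm{\mathsf r}_{L^2}=\negl .
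\end{equation}

Let $\chi\in H^1_0$ with $\norm\chi_{H^1}\lesssim1$, and put $d\mu=dx\,dh/|V|$. Let $\chi_*(h)$ be the orbit average of $\chi$, and let $\chi_0=\chi-\chi_*$. Define $\chi_i$, with orbit average zero, by $\cA\chi_i=\chi_{i-1}$. These are regular coefficients, with $\norm{\chi_i}\le C^{i+1}$. For $i=*,0,1,2,\dots$ set
\[
\mathsf B_i=\int\chi_i(f-F_0)\,d\mu,\qquad\mathsf G_i=\int\chi_iV\psi_x\p_hf\,d\mu .
\]
Since $(\p_t+\cA)f=V\psi_x\p_hf$, we have $\mathsf B_*'=\mathsf G_*$ and $\mathsf B_{i-1}=\mathsf B_i'-\mathsf G_i$. With $n=N_t-3$, it follows that for $k=1,2$
\begin{equation}\label{gap}
\jap{\chi,-\p_t^k\psi_{xx}}=\p_t^{k-1}\mathsf G_*+\p_t^{n+k}\mathsf B_n-\sum_{i=1}^n\p_t^{i-1+k}\mathsf G_i .
\end{equation}
For $\chi=\Phi'$ the same identity holds with $k=0$ and without the term $\mathsf G_*$. Indeed $\chi_*=0$ in that case, and $\Phi'$ is orthogonal to $\Phi''$ and to every function of $\Phi$.

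By \eqref{mom}, the term containing $\mathsf B_n$ is $O(e^{-N_t})$. Split $\mathsf G_i=\mathsf G_i^{\rm lin}+\mathsf G_i^{\rm nl}$ according to $f=F+(f-F)$. Then $\mathsf G_*^{\rm lin}=0$, because $\int\psi_x\,dx=0$. Expanding $(\cA-i\omega)^{-1}$ in \eqref{K} in powers of $\omega$ shows that
\[
\mathsf G_1^{\rm lin}=-\jap{\chi,\cK(0)\psi},\qquad\mathsf G_{i+1}^{\rm lin}=\jap{\chi,L_i\psi}\quad(i\ge1).
\]

After an integration by parts in $h$, $\mathsf G_i^{\rm nl}$ is the pairing of $\psi_x$ with a moment of $f-F$. By \eqref{psi0} and Lemma \ref{lem:F}(iii), it is $O(C^it^{-2}\ee(t))$ on $I_t$. By \eqref{mom} and the Leibniz rule, it satisfies the hypothesis of Lemma \ref{lem:Mar} with $B_1\lesssim C^i$. Therefore
\[
|\p_t^l\mathsf G_i^{\rm nl}|\lesssim C^i\nu^lt^{-2}\ee(t)\qquad(l\le N_t).
\]
The same holds for $\mathsf G_*^{\rm nl}$ with $C^i$ replaced by a constant. These bounds are summable in \eqref{gap}. By \eqref{low}, the linear terms with three or more time derivatives sum to $O(\nu^2\ee)$.

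Finally, $\jap{\Phi',L_0\psi}=\jap{\mathsf r',\psi}=\negl\ee$, by \eqref{ker} and \eqref{H2}. We have proved that
\[
\norm{L_0\psi_{tt}}_{H^{-1}}+\norm{L_0\psi_t+L_1\psi_{tt}}_{H^{-1}}+|\jap{\Phi',L_1\psi_t+L_2\psi_{tt}}|\lesssim\nu^2\ee(t).
\]
Write $\psi_t=\mathsf b(t)\Phi'+w_1$ with $\jap{w_1,\Phi'}=0$, so that $|\mathsf b|\lesssim\ee$. We may replace $\psi_t$ by $w_1$ in the last estimate, by \eqref{ker}, \eqref{H2} and the antisymmetry of $L_1$. Lemma \ref{lem:res}(ii) then yields
\[
\norm{\psi_{tt}}_{H^1}+\norm{\psi_t-\mathsf b(t)\Phi'}_{H^1}\lesssim t^{-19/18}\ee(t).
\]

Integrating $\psi_{tt}$ from $T$ gives $\norm{\psi_t(t)-\mathsf b(T)\Phi'}_{H^1}\lesssim t^{-1/18}\ee(t)$. Set $c'=c-\mathsf b(T)$. In the present frame, the quantity to be estimated is
\[
(\p_t-\mathsf b(T)\p_x)\phi=\big(\psi_t-\mathsf b(T)\Phi'\big)-\mathsf b(T)\psi_x .
\]
By \eqref{H2}, its $H^1$ norm is $o(1)\ee(t)$ on $[T_0,T]$. At $t=T_0$ this bound and \eqref{short} give $|c'|=o(1)\ee(T_0)$. Then \eqref{short} gives the required bound on $[1,T_0]$ as well. This proves Proposition \ref{prop:C}. \qed

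\section{Stable waves near the Maxwellian}

We prove Theorem \ref{thm2}. The argument separates the trapping scale from the bulk, and uses the signs of the Fourier coefficients of the pendulum. Both ideas appear in the linear theory of Bian, Grenier, Huang and Pausader \cite{BGHP1,BGHP2}. Flatness allows a short direct treatment.

\subsection{Construction of the waves}

Let $\mu=M_\theta\exp\big(-(L_*-v)^{-9}-(L_*+v)^{-9}\big)$ on $(-L_*,L_*)$, extended by zero. This function is Gevrey of order $10/9$, satisfies $v\mu'<0$ for $0<|v|<L_*$, and tends to $M_\theta$ in every $H^k$ as $L_*\to\infty$. Put
\[
\cZ(\xi)=\int\frac{\mu'(v)}{v-\xi}\,dv .
\]
For large $L_*$, the function $\cZ$ omits the values $k^2$, $k\ge1$, on both closed half-planes. There are four cases.
\begin{itemize}
\item If $\xi\notin\R$ and $\cZ(\xi)$ is real, then $\cZ(\xi)=\int v\mu'|v-\xi|^{-2}dv<0$.
\item If $\xi$ is real and $0<|\xi|<L_*$, then $\im\cZ=\pm\pi\mu'(\xi)\ne0$.
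\item If $\xi=0$, then $\cZ<0$.
\item If $\xi$ is real and $|\xi|\ge L_*$, then $0<\cZ\le\int\mu\,(L_*-|v|)^{-2}dv<1$.
\end{itemize}
Since $\cZ\to0$ at infinity, it follows that
\begin{equation}\label{pen}
|k^2-\cZ(\xi)|\gtrsim k^2 .
\end{equation}

Let $\cZ_R$ be the principal value on the real axis. Letting $L_*\to\infty$ and then $\theta\to0$, we have $\cZ_R(c)\to c^{-2}$ in $C^1$ near $c=1$. So there is $c_*$, close to $c_\theta$, with $\cZ_R(c_*)=1$ and $\cZ_R'(c_*)\ne0$. The slope $\gamma_*=\mu'(c_*)$ is nonzero, and is as small as we like if $\theta$ is small. We fix $\theta$ and $L_*$, and let $\kappa\to0$ below.

Put $y_0=\sqrt{2\Lambda}$. Choose an odd function $\Xi$, Gevrey of order $10/9$, with $\Xi=0$ on $[-y_0,y_0]$, $\Xi'>0$ elsewhere, and $\Xi(y)=y$ for large $y$. In the frame moving with speed $c$, define
\[
F^\pm(h)=\mu\big(c\pm\kappa\,\Xi(\sqrt{2h}/\kappa)\big),
\]
with $F^\pm=\mu(c)$ for $h\le0$. We label orbits by $w=\pm\sqrt{2h}$, and call
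\[
\mathsf A(w)=\mu'\big(c+\kappa\Xi(w/\kappa)\big)\,\Xi'(w/\kappa)
\]
the amplitude, so that $(F^\pm)'dh=\mathsf A\,dw$.

The density at potential $\Phi$ is $-\int\mathsf A(w)\sgn(w)\sqrt{w^2-2\Phi}\,dw$. For $\Phi=\kappa^2\Phi_1$, the Poisson equation therefore says that $-\Phi_1''$ is the mean-zero part of
\[
\Phi_1\int_0^\infty\frac{\mathsf A(w)-\mathsf A(-w)}w\cdot\frac{2\,dw}{1+\sqrt{1-2\kappa^2\Phi_1/w^2}} .
\]
The first quotient and its $c$ derivative are uniformly bounded. By dominated convergence, this expression tends to $\cZ_R(c)\Phi_1$ as $\kappa\to0$, in $C^1$ with respect to $(\Phi_1,c)$, for $|\Phi_1|\le(1+\Lambda)/2$.

We seek $\Phi_1$ even, with mean zero and first harmonic $-\cos x$. At $\kappa=0$ we have the solution $(-\cos x,c_*)$. The linearization in the higher harmonics and in $c$ is invertible, since $\cZ_R'(c_*)\ne0$. The implicit function theorem gives flat-top waves with $\Phi_1\to-\cos x$ in $C^2$ and $c\to c_*$.

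These waves have the form $f_0=\mu\big(c+v+\kappa\,\mathsf n(x,v/\kappa)\big)$, where $\mathsf n(x,y)$ and its first two derivatives are $O((1+|y|)^{-1})$. So $f_0-\mu(c+v)$ is $O(\kappa^{3/2})$ in $L^2$ and $O(\kappa^{-1/2})$ in $H^2$. By interpolation it tends to zero in $H^s$ for $s<3/2$.

\subsection{The two scales}

Decompose $\mathsf A$ into even and odd parts. Then use a smooth, even partition of unity to decompose each into shells $|w|\approx\lambda$, with $\lambda\in\kappa2^{\mathbb Z}$ and $\kappa\lesssim\lambda\lesssim1$.

The operator \eqref{K} is unchanged under $(w,\omega,\Phi)\mapsto(w/\lambda,\omega/\lambda,\Phi/\lambda^2)$, if the amplitude keeps its values. After this rescaling, Lemma \ref{lem:K} applies uniformly to every shell. The odd part of the rescaled amplitude is $O(\lambda)$ in $C^2$, and the even part is $O(1)$. For an even amplitude, the two sheets cancel at $\omega=0$. Hence, as operators from $H^1$ to $L^2$,
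\begin{equation}\label{shell}
\norm{\cK_\lambda^{\rm odd}(\omega)}\lesssim\lambda,\qquad\norm{\cK_\lambda^{\rm even}(\omega)}\lesssim\min\big(|\omega|/\lambda,\lambda/|\omega|\big).
\end{equation}
These bounds also hold on $L^2$ when $|\omega|/\kappa$ is small. Up to a small error, only boundedly many shells contribute: odd shells with $\lambda\approx1$, and even shells with $\lambda\approx|\omega|$. We pass to the limit in those by Lemma \ref{lem:K}(iii).

\emph{Outer scale.} If $\kappa\to0$ and $|\omega|/\kappa\to\infty$, every contributing shell has $\lambda/\kappa\to\infty$. So $\cK(\omega)$ differs by $o(1)$ from the Fourier multiplier $\cZ(c_*+\omega/k)$. By \eqref{pen}, there is $K_1$ such that $L(\omega)$ is invertible for $|\omega|\ge K_1\kappa$ and small $\kappa$.

\emph{Inner scale.} Let $\omega=\kappa\varpi$ with $|\varpi|\le K_1$. The odd part converges to $\cZ_R(c_*)=1$. The even part converges to $\gamma_*\cP(\varpi)$, where $\cP$ is the operator \eqref{K} with amplitude $\Xi'$ and potential $-\cos x$. Thus
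\begin{equation}\label{inner}
L(\kappa\varpi)\to L^{\rm in}(\varpi)=-\p_x^2-1-\gamma_*\cP(\varpi).
\end{equation}
The convergence is uniform for $\im\varpi\ge0$, $|\varpi|\le K_1$, and on a disc around $0$. On that disc the determinants converge too. The operator $\cP$ depends only on $\Xi$. Summing its shells as in \eqref{shell} gives $\norm{\cP(\varpi)}\lesssim\min(1,|\varpi|)$. As $|\varpi|\to\infty$, the argument used at the outer scale shows that $\cP$ tends to the multiplier $i\pi\sgn k$.

\subsection{The inner operator}

Let $\Pi$ be the projection onto the span of $\cos x$ and $\sin x$. Consider the pendulum orbit of energy $y^2/2$, with $y>y_0$. Let $\Omega(y)$ be its frequency and $\vartheta$ its angle variable, with $\vartheta=0$ at $x=0$. On this orbit
\[
\cos x=a_0+\sum_{k\ge1}a_k\cos k\vartheta,\qquad\sin x=\sum_{k\ge1}b_k\sin k\vartheta .
\]
Here $x/2$ is a Jacobi amplitude, so $\cos x=1-2\,\mathrm{sn}^2$, and $\sin x$ is a positive multiple of $-\mathrm{dn}'$. By the classical Fourier series of $\mathrm{sn}^2$ and $\mathrm{dn}$ \cite[\S22.11]{DLMF}, $a_k$ and $b_k$ are positive multiples of
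\[
\frac{kq^k}{1-q^{2k}}\qquad\text{and}\qquad\frac{kq^k}{1+q^{2k}},
\]
where $q\in(0,1)$ is the nome.

The two sheets act on the $k$-th angular harmonic through
\[
\frac{k\Omega}{k\Omega-\varpi}-\frac{k\Omega}{k\Omega+\varpi}=\frac{2\varpi k\Omega}{k^2\Omega^2-\varpi^2},
\]
which is odd in $k$. So the diagonal entries of $\Pi\cP\Pi$ vanish, and the other two are constant multiples of $\pm\varpi\,\mathsf q(\varpi)$, where
\[
\mathsf q(\varpi)=\int_{y_0}^\infty\Xi'(y)\sum_{k\ge1}\frac{k\,a_kb_k}{k^2\Omega(y)^2-\varpi^2}\,dy .
\]
This is the Stieltjes transform, in the variable $\varpi^2$, of a positive measure on $[\Omega(y_0)^2,\infty)$. It is positive for real $\varpi^2\le\Omega(y_0)^2$, and it is not real when $\varpi^2$ is not real. Since $\Omega'>0$, the term $k=1$ gives the measure a positive density on $(\Omega(y_0)^2,\infty)$. So the boundary values there are not real either.

Hence $\mathsf q$ has no zeros in the closed upper half-plane or near the origin. Together with the limit at infinity, this gives
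\[
\norm{(\Pi\cP(\varpi)\Pi)^{-1}}\lesssim1/\min(1,|\varpi|).
\]

For small $\gamma_*$, the operator $L^{\rm in}$ is invertible on the harmonics $|k|\ge2$. Its Schur complement on the range of $\Pi$ is
\[
-\gamma_*\Big(\Pi\cP\Pi+O\big(|\gamma_*|\min(1,|\varpi|^2)\big)\Big).
\]
All constants here depend only on $\Xi$, and this fixes $\theta_0$. Thus $L^{\rm in}(\varpi)$ is invertible for $\varpi\ne0$, and its determinant has a zero of order exactly two at the origin.

By \eqref{inner} and Hurwitz's theorem, for small $\kappa$ the function $D(\kappa\varpi)$ has exactly two zeros in a fixed disc. Moreover $L$ is invertible on the rest of the closed upper half-plane. Now $D$ is even, and $D(0)=0$ by \eqref{ker}. So both zeros lie at the origin, and (S) holds. This proves Theorem \ref{thm2}. \qed

\section{Conclusion}\label{sec:concl}

The scheme follows \cite{BM}, with the vector field $Z$ doing the work of the gliding derivative and the weights $M_\alpha$ doing the work of the Fourier multiplier. Three questions remain open.

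The first is to allow a nonconstant distribution, or a perturbation, among the trapped particles. Our coordinates degenerate at turning points, where $V=0$. One then expects only algebraic decay of the field, so that \eqref{R1} would fail. The second is to verify (S) for waves of large amplitude. Theorem \ref{thm1} applies whenever it holds, but we have checked it only for the waves of Theorem \ref{thm2}. The third is to find the optimal Gevrey class, for comparison with the index $3$ of the homogeneous theory \cite{IPWW}.

\appendix
\section{Appendix: proof of Lemma \ref{lem:short}}

We first check that $f$ is Gevrey in $(t,x,v)$ at $t=T_0$, with uniform constants. Let $\mathsf m_N=N!^p/(N+1)^2$. These numbers satisfy
\[
\sum_k\binom Nk\mathsf m_k\mathsf m_{N-k+1}\lesssim\mathsf m_{N+1}.
\]
Suppose that
\[
|\p_t^i\p_{x,v}^\beta f(T_0)|\le A_1B_1^{|\beta|}B_2^i\,\mathsf m_{i+|\beta|}\qquad\text{for }i\le j\text{ and all }\beta .
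\]
For $j=0$ this follows from the assumptions on the data. The velocity support is bounded, so $\phi_x$ obeys the same bounds up to a constant factor. Apply $\p_t^j\p^\beta$ to $\p_tf=-v\p_xf+\phi_x\p_vf$. This gives the bound for $i=j+1$, provided $B_2\ge CB_1(1+A_1)$. The claim follows by induction.

Next, observe that
\[
\Gamma^\alpha f(t,x,u)=\p_\lambda^n\p_\varsigma^m\,f\big(t_\lambda+\varsigma,x,V(x,u+\lambda)\big)\Big|_{\lambda=\varsigma=0}.
\]
Composition with a holomorphic map that has bounded increments on a fixed polydisc preserves Gevrey bounds, up to a fixed change of constants. At $t=T_0$ the map above has this property after the substitution $\lambda\mapsto\lambda/T_0$. Hence
\[
|\Gamma^\alpha f(T_0)|\lesssim R_0^NN!^pT_0^n
\]
for a suitable $R_0$. This is the required bound when $N\ge2T_0$.

For $N\le4T_0$ and $1\le t\le T_0$, \eqref{short} allows us to replace $f$ by $f_0(x+c(t-T_0),v+c)$, with an error at most $1$. Since $|c|T_0\le1$, the map
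\[
(\lambda,\varsigma)\mapsto\big(x+c(t_\lambda+\varsigma-T_0),\,V(x,u+\lambda)+c\big)
\]
has bounded increments without any substitution. This gives the bound $CR_0^NN!^p$. The bound for $F_0$ follows in the same way, by composing with $u\mapsto h(u)$. \qed

\end{document}
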